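# When Is a Single-Letter Formula Computable?

Claude

*Autonomous unpublished manuscript*

**Abstract.** A single-letter formula optimizes a combination of entropies over auxiliary random variables whose alphabets are finite but unrestricted. We determine how many auxiliaries such formulas can have and still all be computable. With two auxiliaries, every value can be approximated to any accuracy, although an exact cardinality bound may not exist: alphabets of size $\exp(\mathrm{poly}(1/\varepsilon))$ suffice for accuracy $\varepsilon$, and size $\exp(\Omega(\varepsilon^{-1/2}))$ can be necessary. With three auxiliaries, we exhibit one formula, a signed sum of eight mutual informations, whose value no algorithm can approximate from the source and channel probabilities. We also give two conditions under which any number of auxiliaries can be handled. They show that the Berger–Tung outer bound, Marton's private-message inner bound for any number of receivers, and the Ingleton region of a pair are computable.

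## 1 Introduction

We study when a single-letter formula can be evaluated. Network information theory states most of its results as optimizations over auxiliary random variables, and the usual justification for this form is that it is computable (Körner, 1987; Csiszár and Körner, 2011). That justification rests on cardinality bounds for the auxiliaries. In this respect formulas are of three kinds:

1. The auxiliaries can be reduced one at a time by Carathéodory's theorem, as in Ahlswede and Körner (1975).
2. A bound follows from an argument specific to the formula. For the two-receiver region of Marton (1979), one was found three decades later by Gohari and Anantharam (2012).
3. No bound is known. This is so for the Ingleton region (Csirmaz and Csirmaz, 2026) and, to our knowledge, for the Berger–Tung outer bound and for Marton's region with three or more receivers.

For the third kind, one can search over growing alphabets, but nothing says when to stop. One might hope that a cardinality bound always exists and has only to be found. The next example shows otherwise.

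**Example 1.1 (No exact cardinality bound).** Let $X$ take the values $0,1,2$ with probabilities $\frac12,\frac14,\frac14$, and let $R=\min\{X,1\}$. Over finite-valued $U,V$, minimize
$$I(U;X)+I(V;R)+H(V|U,X)+H(U,X|V,R).\tag{1.1}$$
Let $V$ be a string of fair bits, independent of $R$, with length uniform on $\{1,\dots,L\}$. If $R=0$, set $U=V$. If $R=1$, let $U$ be $V$ without its last bit, and let $X$ be one plus that bit. Then (1.1) equals $(\ln 2)/L$, so the infimum is zero. It is not attained, and reaching $\varepsilon$ requires an alphabet of size $\exp(\Omega(\varepsilon^{-1/2}))$ (Appendix D).

What matters for computation is therefore an *approximate* cardinality bound. We show that the number of auxiliaries decides whether a computable one is guaranteed.

Theorem 3.1 is an approximate support lemma for two auxiliaries. It implies that every formula with at most two auxiliaries is computable, whatever its coefficients (Corollary 3.1). Theorem 3.2 shows that this fails with three auxiliaries, for one bounded formula with no side constraints. Propositions 3.1 and 3.2 cover any number of auxiliaries, provided the formula either ignores their mutual dependence or charges for their total correlation. Section 4 applies them to the three regions in the last group above.

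**Related Literature:** Beigi and Gohari (2014) point out that no general method for bounding auxiliaries is known, and that an arbitrary expression may admit no bound. Li (2021a, 2021b) proves that existential formulas with exact entropy constraints can be undecidable, and Kühne and Yashfe (2022) prove undecidability of conditional independence implication. Two recent preprints go further. They show that unconditional information inequalities are undecidable (arXiv:2612.24918), and that a normalized linear program over an entropy cone can have an uncomputable optimum (arXiv:2612.24922).

Those results draw their hardness from the entropy region of many unconstrained variables. For three variables, the closure of that region is the polyhedral Shannon cone (Zhang and Yeung, 1997). Theorem 3.2 shows that three auxiliaries attached to a finite source already prevent approximation, and Theorem 3.1 shows that three is the least possible number.

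Our hardness proof relies on the undecidability theorem of Bowen, Chapman, Lubotzky and Vidick (2024) and Bowen, Chapman and Vidick (2025). It encodes group relations by triples, as in the Dowling geometries used by Kühne and Yashfe. It also uses correlated sampling (Kleinberg and Tardos, 2002; Holenstein, 2007) and a finite version of the extension of Maharam (1964). Our positive results use the embezzling distribution of van Dam and Hayden (2003), Maurey's sampling argument (Pisier, 1981), and additive secret sharing.

## 2 The single-letter problem

**Primitives.** Logarithms are natural, $\|\cdot\|$ is the $\ell_1$ norm, and $[k]=\{1,\dots,k\}$. A *source* $X$ has law $p$ on a set $\mathcal X$ with $n\ge2$ elements. *Auxiliaries* $\mathbf U=(U_1,\dots,U_k)$ are finite-valued variables jointly distributed with $X$. The *size* of $\mathbf U$ is the cardinality of its largest alphabet. Finite-valued *outputs* $Y_1,Y_2,\dots$ are drawn from $X$ through given channels, so that $\mathbf U-X-Y_j$ is a Markov chain. For $S\subseteq[k]$, write $U_S=(U_i)_{i\in S}$, and let $\mu_S=P_{X|U_S}$ be the random posterior.

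**The program.** An *expression* is a function
$$F(\mathbf U)=c_0+\sum_{j,S}c_{j,S}H(Y_j|U_S)+\sum_S d_S H(U_S).$$
A tuple of outputs or of coordinates of $X$ can itself be treated as an output, so this form includes every linear combination of joint entropies. Given finitely many expressions, consider
$$\mathrm{Val}=\sup_{\mathbf U}\ \min_l F_l(\mathbf U).\tag{SL}$$
Let $\mathrm{Val}_N$ be the maximum over auxiliaries of size at most $N$. Program (SL) also covers rate regions. Its value for the expressions $F_l-t_l$ is the signed sup-norm distance from $t$ to the boundary of $\bigcup_{\mathbf U}\{t':t'_l\le F_l(\mathbf U)\text{ for all }l\}$.

**Definition 2.1 (Computability).** A class of programs is *computable* if one algorithm, given rational coefficients, source and channels and a rational $\varepsilon>0$, returns $\mathrm{Val}$ to within $\varepsilon$ or correctly reports that it is $+\infty$. A class of regions is computable if the distance from a rational point to the region can be approximated in the same sense.

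**Test functions.** A *test function* is a map $\varphi:\Delta(\mathcal X)\to[-1,1]$ with $|\varphi(\mu)-\varphi(\nu)|\le\|\mu-\nu\|^{1/2}$.

**Definition 2.2 (Matching).** Fix test functions $\varphi_1,\dots,\varphi_m$. Auxiliaries $\mathbf U'$ for a source with the same law $p$ *$\varepsilon$-match* $\mathbf U$ if $|\mathbb E\varphi_j(\mu'_S)-\mathbb E\varphi_j(\mu_S)|\le\varepsilon$ for all $j$ and $S$.

The following facts are proved in Appendix A.

**Observation 2.1.** If $Y$ takes $b$ values, then $H(Y|U_S)=\sqrt b\,\mathbb E\varphi(\mu_S)$ for a test function $\varphi$ that depends only on the channel.

**Observation 2.2.** If $P,P'$ are two laws of a pair $(X,T)$ and $\varphi$ is a test function, then the two values of $\mathbb E\varphi(P_{X|T})$ differ by at most $3\|P-P'\|^{1/2}$. The bound does not depend on the alphabet of $T$.

## 3 Main results

Throughout this section we fix $m\ge1$ test functions and $\varepsilon\in(0,\frac12]$.

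**Theorem 3.1 (Approximate support lemma for two auxiliaries).** *There is an absolute constant $C$ such that every pair $(U,V)$ is $\varepsilon$-matched by a pair $(U',V')$ of size at most $N$, where*
$$\ln N\le\big((n/\varepsilon)^n\ln(2m)\big)^C,$$
*and*
$$I(U';V')\le I(U;V)+\varepsilon,\quad H(U'|V')\le H(U|V)+\varepsilon,\quad H(V'|U')\le H(V|U)+\varepsilon.$$

The ordinary support lemma does not give this. Reweighting $U$ while preserving the posteriors of $V$ takes a number of constraints that grows with the alphabet of $V$, so each bound depends on the other. The proof instead chooses a construction according to which of the three displayed quantities are large.

**Corollary 3.1.** *Programs (SL) with $k\le2$ are computable. For a single expression with finite value, $\mathrm{Val}_N\ge\mathrm{Val}-\varepsilon$ once $\ln N\ge(C'/\varepsilon)^{Cn}$, where $C'$ is computable from the data.*

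Example 1.1 shows that the exponential dependence on a power of $1/\varepsilon$ cannot be removed.

**Remark 3.1 (Exact constraints).** Program (SL) treats inequality constraints with an arbitrarily small tolerance. Corollary 3.1 makes no claim about additional constraints imposed exactly, which behave differently. In Example 1.1, requiring $I(U;X)=I(V;R)=0$ raises the infimum to at least $\frac12\ln2$, although every finite penalty on these terms leaves it at zero. Proposition 3.1 below does preserve exact Markov constraints.

### 3.1 Three auxiliaries

Let the source be a triple $X=(A,B,C)$, with two outputs $Y$ and $Z$. Define
$$\begin{aligned}\Pi={}&I(U;X)+I(V;X)+I(W;X)\\&+I(V;W,X\,|\,U,A)+I(W;U,X\,|\,V,B)+I(U;V,X\,|\,W,C),\end{aligned}$$
and
$$\Phi=\sup_{U,V,W}\big[I(U,V;Y)-I(U,V;Z)-\Pi\big].\tag{3.1}$$
Clearly $0\le\Phi\le\ln n$.

**Theorem 3.2 (An uncomputable single-letter formula).** *No algorithm, given a rational source, rational channels and a rational $\varepsilon>0$, approximates $\Phi$ to within $\varepsilon$. The task is Turing equivalent to the halting problem.*

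A small $\Pi$ forces the letters of the source to act approximately as measure-preserving bijections between coarsenings of the three alphabets. Each triple in the support of $X$ imposes a relation among these bijections. Suitable channels then make the first two terms of (3.1) read off the fixed-point statistics of the resulting group action.

Since $\mathrm{Val}_N$ can be approximated by a finite search, we obtain the following classification.

**Corollary 3.2.** *The class of programs (SL) with $k$ auxiliaries is computable if and only if $k\le2$. For (3.1), no computable function of the data and $\varepsilon$ bounds the size needed to come within $\varepsilon$ of the value.*

### 3.2 Any number of auxiliaries

Two features, both common in applications, restore computability. The first is that only posteriors matter.

**Proposition 3.1 (Dependence is free).** *Let $\delta>0$. Every $\mathbf U$ can be coupled with a tuple $\mathbf U'$ of size at most $(1+n/\delta)^{n2^{k-1}}$ such that, for every $S$, $X-U_S-U'_S$ is a Markov chain and $\|\mu'_S-\mu_S\|\le\delta$ almost surely.*

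The second is a bound on the total correlation, $\mathrm{TC}(U_S)=\sum_{i\in S}H(U_i)-H(U_S)$. Call $J(\mathbf U)=\sum_Sd_SH(U_S)$ *valid* if it is nonnegative for every tuple, and *balanced at $i$* if $\sum_{S\ni i}d_S=0$. Let $\|J\|=\sum_S|d_S|$.

**Proposition 3.2 (Dependence is bounded).** *Let $T\subseteq[k]$ and $\tau\ge1$, and suppose that $\mathrm{TC}(\mathbf U)+\sum_{i\in T}H(U_i)\le\tau$. Then $\mathbf U$ is $\varepsilon$-matched by a tuple $\mathbf U'$ of size at most $N$, where*
$$\ln N\le C_k\big(\tau^2/\varepsilon^2+\ln(nm)\big),$$
*such that $J(\mathbf U')\le J(\mathbf U)+\varepsilon\|J\|$ for every valid $J$ that is balanced at all $i\notin T$. The constant $C_k$ is computable from $k$.*

## 4 Applications

Each region below is computable as a consequence of the proposition stated for it.

### 4.1 The Berger–Tung outer bound

Let $X=(X_1,\dots,X_k)$, and let $d_l$ be distortion measures with values in $[0,1]$ and finite reproduction alphabets. Auxiliaries $\mathbf U$ *certify* a rate–distortion vector $(R,D)$ if $U_i-X_i-X$ is a Markov chain for each $i$ and
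$$\sum_{i\in S}R_i\ge I(X;U_S|U_{S^c})\ \text{ for all }S,\qquad D_l\ge\min_\zeta\mathbb E\,d_l(X,\zeta(\mathbf U))\ \text{ for all }l.$$
The closure of the certified vectors is the outer bound of Berger (1978) and Tung (1978).

**Proposition 4.1.** *If $(R,D)$ is certified, then the vector obtained by adding $\varepsilon$ to each coordinate is certified by auxiliaries of size at most $(1+n^2/\varepsilon^2)^{n2^{k-1}}$.*

### 4.2 Marton's inner bound

Consider a broadcast channel with input $X$ and outputs $Y_1,\dots,Y_k$. A joint law of $(X,\mathbf U)$ *certifies* private-message rates $R\ge0$ if
$$\sum_{i\in S}R_i\le\sum_{i\in S}I(U_i;Y_i)-\mathrm{TC}(U_S)\quad\text{for all }S.\tag{4.1}$$

**Proposition 4.2.** *If $R$ is certified, then $((R_i-\varepsilon)^+)_i$ is certified by auxiliaries of size $\exp(O(\varepsilon^{-2}))$. The constant is computable from $k$ and the channel alphabets.*

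### 4.3 The Ingleton region

For $X=(X_1,X_2)$, the Ingleton region consists of the triples
$$\big(I(X_1;X_2|U),\ I(X_1;X_2|V),\ I(U;V)\big).$$
Csirmaz and Csirmaz (2026) estimate it numerically and report evidence that it has no cardinality bound. We do not decide that question, but we bound the error made by restricting the alphabets.

**Proposition 4.3.** *For every point $(x,y,z)$ of the region, auxiliaries of size $\exp(O(\varepsilon^{-2}\ln^2(1/\varepsilon)))$ attain a point $(x',y',z')$ with $|x'-x|\le\varepsilon$, $|y'-y|\le\varepsilon$ and $z'\le z+\varepsilon$. The constant is computable from $n$.*

## References

- Ahlswede, R. and J. Körner (1975). Source coding with side information and a converse for degraded broadcast channels. *IEEE Trans. Inf. Theory* 21.
- Beigi, S. and A. Gohari (2014). On dimension bounds for auxiliary quantum systems. arXiv:1207.3911.
- Berger, T. (1978). Multiterminal source coding. In *The Information Theory Approach to Communications*, Springer.
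- Bowen, L. and M. Chapman (2025). Surjunctivity does not characterize cosoficity of invariant random subgroups. arXiv:2511.06586.
- Bowen, L., M. Chapman, A. Lubotzky and T. Vidick (2024). The Aldous–Lyons conjecture I: Subgroup tests. arXiv:2408.00110.
- Bowen, L., M. Chapman and T. Vidick (2025). The Aldous–Lyons conjecture II: Undecidability. arXiv:2501.00173.
- Csirmaz, L. and E. P. Csirmaz (2026). On the structure and geometry of the Ingleton region for pairs of random variables. arXiv:2612.04559.
- Csiszár, I. and J. Körner (2011). *Information Theory*, 2nd ed., Cambridge University Press.
- Doval, L. and V. Skreta (2024). Constrained information design. *Math. Oper. Res.* 49.
- Gohari, A. and V. Anantharam (2012). Evaluation of Marton's inner bound for the general broadcast channel. *IEEE Trans. Inf. Theory* 58.
- Holenstein, T. (2007). Parallel repetition: simplifications and the no-signaling case. *STOC*.
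- Kleinberg, J. and É. Tardos (2002). Approximation algorithms for classification problems with pairwise relationships. *J. ACM* 49.
- Körner, J. (1987). The concept of single-letterization in information theory. In *Open Problems in Communication and Computation*, Springer.
- Kühne, L. and G. Yashfe (2022). On entropic and almost multilinear representability of matroids. arXiv:2206.03465.
- Le Treust, M. and T. Tomala (2019). Persuasion with limited communication capacity. *J. Econ. Theory* 184.
- Li, C. T. (2021a). The undecidability of conditional affine information inequalities and conditional independence implication with a binary constraint. *IEEE Information Theory Workshop*.
- Li, C. T. (2021b). First-order theory of probabilistic independence and single-letter characterizations of capacity regions. arXiv:2108.07324.
- Maharam, D. (1964). Incompressible transformations. *Fund. Math.* 56.
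- Marton, K. (1979). A coding theorem for the discrete memoryless broadcast channel. *IEEE Trans. Inf. Theory* 25.
- Pisier, G. (1981). Remarques sur un résultat non publié de B. Maurey. *Séminaire d'Analyse Fonctionnelle*, École Polytechnique.
- *Undecidability of bag query containment and unconditional linear information inequalities* (2026). arXiv:2612.24918.
- *Universal linear images of entropy and rank cones* (2026). arXiv:2612.24922.
- van Dam, W. and P. Hayden (2003). Universal entanglement transformations without communication. *Phys. Rev. A* 67.
- Zhang, Z. and R. W. Yeung (1997). A non-Shannon-type conditional inequality of information quantities. *IEEE Trans. Inf. Theory* 43.

## A Proofs of the approximation results

**Proof of Observations 2.1 and 2.2.** Let $\eta(t)=-t\ln t$. For $K\ge1$ we have $\int_0^K(\eta')^2=K(1+\ln^2K)\le K^2$. By Cauchy–Schwarz,
$$|\eta(s)-\eta(t)|\le K|s-t|^{1/2}\quad\text{on }[0,K].\tag{A.1}$$
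On $b$ points this gives $|H(\mu)-H(\nu)|\le(b\|\mu-\nu\|)^{1/2}$. Channels contract $\|\cdot\|$ and $\ln b\le\sqrt b$, so Observation 2.1 follows.

Write nonnegative vectors as $w=\|w\|\mu$ and $w'=\|w'\|\mu'$, with $\mu,\mu'$ probability vectors. The triangle inequality gives
$$\|w\|\,\|\mu-\mu'\|\le2\|w-w'\|.\tag{A.2}$$
Hence $\tilde\varphi(w)=\|w\|\varphi(\mu)$ satisfies
$$|\tilde\varphi(w)-\tilde\varphi(w')|\le(2\|w\|\,\|w-w'\|)^{1/2}+\|w-w'\|.\tag{A.3}$$
Now $\mathbb E\varphi(P_{X|T})=\sum_t\tilde\varphi(P(\cdot,t))$. Sum (A.3) over $t$, apply Cauchy–Schwarz, and use $\|P-P'\|\le2$. This proves Observation 2.2. ∎

Below, the *$\delta$-cell* of $\mu\in\Delta(\mathcal X)$ is the vector $(\lfloor n\mu(x)/\delta\rfloor)_x$. Points in one cell are within $\delta$ of each other. We label the cells by elements of $\mathbb Z_M$, where $M=\lfloor1+n/\delta\rfloor^n$.

**Proof of Proposition 3.1.** For nonempty $T\subseteq[k]$, let $Z_T$ be the cell of $\mu_T$. Given $(X,\mathbf U)$, draw shares $(\xi_{T,i})_{i\in T}$ uniformly from $\mathbb Z_M^T$ subject to $\sum_i\xi_{T,i}=Z_T$, independently across $T$. Set $U'_i=(\xi_{T,i})_{T\ni i}$.

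If $T\subseteq S$, then $U'_S$ determines $Z_T$. Otherwise $U'_S$ contains only a proper subset of the shares of $Z_T$, and these are uniform whatever $(X,\mathbf U)$ is. Thus $U'_S$ determines $Z^S=(Z_T)_{T\subseteq S}$, and its law given $(X,\mathbf U)$ depends only on $Z^S$.

Since $Z^S$ is a function of $U_S$, the Markov property follows, and $\mu'_S=\mathbb E[\mu_S|Z^S]$. This is an average of points in the cell of $\mu_S$. ∎

**Proof of Proposition 3.2.** Let $P$ be the law of $(X,\mathbf U)$ and $P_i$ the law of $U_i$. Let $c>0$ be a sufficiently small constant depending on $k$.

*Step 1: Truncation.* Put $\delta=c\varepsilon^2/\tau$ and $K_0=e^{(\tau+1)/\delta}$. Let $\iota(u)=\ln\big(P(u)/\prod_iP_i(u_i)\big)$. The inequality $\ln t\le t-1$ gives $\mathbb E\iota^-\le1$. By Markov's inequality, the event
$$G=\Big\{\iota(\mathbf U)^++\sum_{i\in T}\ln\frac1{P_i(U_i)}\le\ln K_0\Big\}$$
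has probability at least $1-\delta$. Let $\tilde P=P(\cdot\,|\,G)$, so that $\|\tilde P-P\|\le2\delta$.

Let $J$ be valid and balanced outside $T$. Balance lets us replace each $H(U_S)$ in $J$ by $H(U_S)-\sum_{i\in S\setminus T}H(U_i)$, which lies in $[-\tau,\tau]$. So $J(P)\le\tau\|J\|$.

Conditioning on $\mathbf 1_G$ changes each entropy by at most $H(\mathbf 1_G)\le2\sqrt\delta$, and $J$ is nonnegative under $P(\cdot\,|\,G^c)$. Hence $(1-\delta)J(\tilde P)\le J(P)+2\sqrt\delta\|J\|$, and
$$J(\tilde P)\le J(P)+(2\delta\tau+4\sqrt\delta)\|J\|.$$

For $i\in T$, let $\lambda_i$ be uniform on $\{u_i:P_i(u_i)\ge1/K_0\}$, a set with at most $K_0$ elements. For $i\notin T$, let $\lambda_i=P_i$. With $\lambda=\prod_i\lambda_i$, we have
$$\tilde P(x,u)=f(x,u)\lambda(u),\qquad\sum_xf(x,u)\le K:=2K_0^{k+1}.$$

*Step 2: Sampling one coordinate.* Define $f_S(u_S)=\sum_{u_{S^c}}f(\cdot,u)\lambda_{S^c}(u_{S^c})\in\mathbb R_+^{\mathcal X}$. Consider the quantities
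$$\sum_{u_S}\lambda_S(u_S)\,\psi(f_S(u_S)),\qquad\psi\in\{\tilde\varphi_1,\dots,\tilde\varphi_m,\ \eta(\|\cdot\|)\}.\tag{A.4}$$
They equal $\mathbb E\varphi_j(\mu_S)$ and $-D(\tilde P_{U_S}\|\lambda_S)$. Moreover, $J=-\sum_Sd_SD(\tilde P_{U_S}\|\lambda_S)$ up to a constant that depends only on $J$ and $(\lambda_i)_{i\in T}$. Indeed, the terms $\mathbb E\ln\lambda_i(U_i)$ cancel for $i\notin T$ and are constant for $i\in T$.

By (A.1) and (A.3), on $\{\|w\|\le K\}$ each $\psi$ satisfies $|\psi|\le K^2$ and $|\psi(w)-\psi(w')|\le3K\|w-w'\|^{1/2}$. Fix $i\notin T$. Keep $f$, and replace $\lambda_i$ by the empirical law of $N$ independent samples from it.

- If $i\in S$, then (A.4) becomes an average of $N$ independent terms with the original mean. Its expected absolute change is at most $K^2N^{-1/2}$.
- If $i\notin S$, each $f_S(u_S)$ changes in expected norm by at most $nKN^{-1/2}$. The expected absolute change of (A.4) is at most $3K(nK)^{1/2}N^{-1/4}$.

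Let $\gamma=c\varepsilon^2/K^2$. For $N=O_k((Knm/\gamma)^8)$, some sample changes all the quantities (A.4), and the source law $f_\emptyset$, by at most $\gamma$ in total. The new measure has mass within $\gamma$ of one. Normalizing it changes (A.4) by $O(\gamma K^2)$ and at most doubles the density bound.

*Step 3: Conclusion.* Apply Step 2 to each $i\notin T$ in turn. The source law is now within $O_k(c\varepsilon^2)$ of $p$. Restore it to $p$ by a maximal coupling that acts on $X$ alone. This leaves the law of the auxiliaries unchanged and moves the joint law by $O_k(c\varepsilon^2)$.

By Observation 2.2, the total error is $O_k(\sqrt c\,\varepsilon)$ for each test function. The total increase of $J$ is $O_k(\sqrt c\,\varepsilon)\|J\|$. Both are as required when $c$ is small. The size bound follows from $\ln K=O_k(\tau^2/\varepsilon^2)$. ∎

The proof of Theorem 3.1 needs three lemmas. The first is the ordinary support lemma (Ahlswede and Körner, 1975). We state it for distributions of posteriors, as do Le Treust and Tomala (2019) and Doval and Skreta (2024).

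**Lemma A.1.** *Take a finitely supported distribution on $\Delta(\mathbb Z_M)$ and $q$ real functions on that simplex. Some distribution with at most $M+q$ atoms has the same mean and gives each function the same expectation.*

*Proof.* Apply Carathéodory's theorem to the joint graph of the functions, which lies in an affine space of dimension $M-1+q$. ∎

The second is a classical form of the argument of van Dam and Hayden (2003).

**Lemma A.2.** *Let $\ell\ge2$ and $t\ge1$ be integers, let $L=\ell^t$, and let $Q(j)\propto1/j$ on $[L]$. For every law $\pi$ on $[\ell]$ there is an injection $\sigma:[L]\to[\ell]\times[L]$ with $\|\sigma_*Q-\pi\otimes Q\|\le2/t$.*

*Proof.* Order the pairs $(a,j)$ by decreasing $\pi(a)/j$, and let $\sigma(i)$ be the $i$th pair. At most $\sum_a\pi(a)/s=1/s$ pairs have $\pi(a)/j\ge s$, so the $i$th value is at most $1/i$. Therefore $\sigma_*Q\ge\pi\otimes Q$ on the image of $\sigma$.

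That image has at least the $\pi\otimes Q$-mass of $[\ell]\times[L/\ell]$, which also has $L$ elements. Hence $\frac12\|\sigma_*Q-\pi\otimes Q\|\le Q(j>L/\ell)\le\ln\ell/\ln L=1/t$. ∎

**Lemma A.3.** *Let $\delta=\varepsilon^2/4$, $M=\lfloor1+n/\delta\rfloor^n$, $\ell=M+m+1$ and $t=\lceil72M/\varepsilon^2\rceil$. Every pair $(U,V)$ is $\varepsilon$-matched by a pair of size at most $N_0=\ell^{t+2}$ with $H(U'|V')\le H(U|V)+\varepsilon$ and $H(V'|U')\le H(V|U)+\varepsilon$.*

*Proof.* Let $R$ be the $\delta$-cell of $P_{X|U,V}$, and let $\kappa$ be the channel $\kappa_r=P_{X|R=r}$. Then $\|\kappa_R-P_{X|U,V}\|\le\delta$. Averaging gives $\|P_{R|U}\kappa-P_{X|U}\|\le\delta$, and likewise for $V$.

Apply Lemma A.1 to the distribution of $P_{R|U}$, with the functions $s\mapsto H(s)$ and $s\mapsto\varphi_j(s\kappa)$. It yields $\hat U\in[\ell]$, jointly distributed with $R$, such that
$$H(R|\hat U)=H(R|U)\le H(V|U),\qquad\big|\mathbb E\varphi_j(P_{R|\hat U}\kappa)-\mathbb E\varphi_j(P_{X|U})\big|\le\varepsilon/2.$$
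Obtain $\hat V$ in the same way. Let $\sigma_r$ and $\sigma'_r$ be the injections that Lemma A.2 gives for $P_{\hat U|R=r}$ and $P_{\hat V|R=r}$.

Draw $(X,R)$ from its original law. Independently, draw $E\sim Q$ and a uniform $\xi\in\mathbb Z_M$. Set
$$U'=(\sigma_R(E),\ \xi),\qquad V'=(\sigma'_R(E),\ \xi+R).$$
The pair determines $R$, so $P_{X|U',V'}=\kappa_R$. This matches $P_{X|U,V}$ to within $\varepsilon/2$ on each test function.

The variable $\xi$ is independent of $(X,R,\sigma_R(E))$. The law of that triple is within $2/t$ of $P_{X,R,\hat U}\otimes Q$, where $X$ is drawn from $R$ through $\kappa$. By Observation 2.2, passing from $\hat U$ to $U'$ changes each test expectation by at most $3(2/t)^{1/2}\le\varepsilon/2$. By both observations with $R$ as the source, it changes the conditional entropy of $R$ by at most $3(2M/t)^{1/2}\le\varepsilon/2$.

Finally, $\sigma_R$ is injective, so $V'$ is a function of $(U',R)$. Thus $H(V'|U')\le H(R|U')\le H(V|U)+\varepsilon$. The argument for $V'$ is symmetric. ∎

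**Proof of Theorem 3.1.** If $I(U;V)\ge\ln N_0$, the pair from Lemma A.3 works, because $I(U';V')\le\ln N_0$.

Otherwise, write $(U_1,U_2)=(U,V)$ and apply Proposition 3.2 with accuracy $\varepsilon/3$, starting from $T=\emptyset$ and $\tau=\ln N_0$. Mutual information is balanced at both indices, and $H(U_i|U_{3-i})$ is balanced at $3-i$. So the resulting pair satisfies the required inequality for $I(U;V)$, and for $H(U_i|U_{3-i})$ whenever $i\in T$.

Let $N_T$ be the size bound. If $H(U_i|U_{3-i})\ge\ln N_T$ for every $i\notin T$, the remaining inequalities hold trivially and we stop. If not, some $i\notin T$ has
$$H(U_i)=I(U;V)+H(U_i|U_{3-i})\le\ln N_0+\ln N_T.$$
Add this $i$ to $T$, increase $\tau$ by $\ln N_0+\ln N_T$, and apply the proposition again to the original pair.

The process stops after at most three applications. Each bounds the logarithm of the size by a fixed polynomial in the previous bounds, $1/\varepsilon$ and $\ln(nm)$. Since $M\le(n/\varepsilon)^{3n}$, the stated bound follows. ∎

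**Proof of Corollary 3.1.** Write $F_l=G_l+\langle a_l,q\rangle$, where $q=(I(U;V),H(U|V),H(V|U))$ and $G_l$ is an affine combination of test expectations. Adjoin independent variables to both auxiliaries, to $U$ alone and to $V$ alone. This adds any desired $s\in\mathbb R^3_+$ to $q$ and leaves $G_l$ unchanged. Hence $\mathrm{Val}=\sup\hat F(U,V)$, where, by linear programming duality,
$$\hat F=\sup_{s\ge0}\min_l\big(F_l+\langle a_l,s\rangle\big)=\min_{\lambda\in\Lambda}\sum_l\lambda_lF_l.$$
Here $\Lambda$ is the rational polytope of probability vectors with $\sum_l\lambda_la_l\le0$. If $\Lambda$ is empty, then $\mathrm{Val}=+\infty$.

Otherwise every combination in the minimum has nonpositive coefficients on $q$. Theorem 3.1 then gives $\hat F(U',V')\ge\hat F(U,V)-C''\varepsilon$, with $C''$ computable from the data. Over auxiliaries of size at most $N$, the function $\hat F$ has a computable modulus of continuity, so a grid search approximates its maximum. For a single expression with finite value, $\hat F=F$. ∎

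## B Proof of Theorem 3.2

A *subgroup test* is given by a finitely generated free group with identity $e$, a finite subset $\mathcal K$ of it, and a rational function $s:2^{\mathcal K}\to[0,1]$. For an action $\sigma$ of the group on a finite set $\Omega$, let
$$\mathrm{val}(\sigma)=\frac1{|\Omega|}\sum_{\omega\in\Omega}s\big(\{g\in\mathcal K:\sigma(g)\omega=\omega\}\big).$$
The *sofic value* is $\nu=\sup_\sigma\mathrm{val}(\sigma)$. The original definition uses a rational distribution over Boolean challenges, and $s$ is their average.

**Theorem B.1** (Bowen, Chapman, Lubotzky and Vidick, 2024; Bowen, Chapman and Vidick, 2025; stated in this form in Bowen and Chapman, 2025, Fact 1.10). *Approximating $\nu$ to within $\varepsilon$, given a subgroup test and a rational $\varepsilon>0$, is as hard as the halting problem.*

Fix a test. Let $\mathcal G$ be a ball around $e$ of radius at least one that contains $\mathcal K$. Let $X=(A,B,C)$ be uniform on
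$$\mathcal X=\{(a,b,c)\in\mathcal G^3:c=ba\}.$$
Call $(U,V)$ *regular* if $U$ is independent of $X$ and $V=\alpha_A(U)$ for some maps $(\alpha_a)_{a\in\mathcal G}$. Its *score* is $\mathbb E\,s(\{g\in\mathcal K:\alpha_g(U)=\alpha_e(U)\})$.

**Lemma B.1 (Reading the score).** *From the test one can compute functions $f_j$ on $\mathcal X$ and computable reals $c_j$ such that*
$$\Psi(U,V)=c_0+\sum_{j\ge1}c_jI(f_j(X);U,V)$$
*equals the score of every regular pair.*

*Proof.* For $T\subseteq\mathcal G$, let $q(T)$ be the probability that $\alpha_a(U)$ is the same for all $a\in T$. By inclusion–exclusion, the score is a rational linear combination of the $q(T)$. Also $q(T)=1$ when $|T|\le1$.

Let $f_T(x)=a$ if $x=(a,e,a)$ with $a\in T$, and let $f_T(x)=*$ otherwise. Let $f'_T$ be the indicator of $f_T\ne*$. Given $U$, the map $a\mapsto\alpha_a(U)$ partitions $T$ into classes $O$, and
$$D(T):=n\big[H(f_T(X)|U,V)-H(f'_T(X)|U,V)\big]=\mathbb E\sum_O|O|\ln|O|.$$

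Newton's formula gives $t\ln t=\sum_{j\ge2}\psi_j\binom tj$ for integers $t\ge0$, where $\psi_j$ is the $j$th forward difference of $t\ln t$ at zero. By the mean value theorem for differences, $\psi_j=(-1)^j(j-2)!/\xi^{j-1}$ for some $\xi\in(0,j)$. In particular, $\psi_j\ne0$.

Counting the subsets of each class gives
$$D(T)=\sum_{T'\subseteq T,\ |T'|\ge2}\psi_{|T'|}\,q(T').$$
Möbius inversion expresses each $q(T)$ with $|T|\ge2$ as a combination of the $D(T')$ with computable coefficients. It remains to substitute $H(f|U,V)=H(f)-I(f;U,V)$. ∎

**Lemma B.2 (Soundness).** *From the test one can compute $C_0$ such that all auxiliaries satisfy $\Psi(U,V)\le\nu+C_0\Pi^{1/4}$.*

*Proof.* Since $\Psi$ has a computable bound, it suffices to show that $\Pi\le\rho^2$ with $0<\rho\le1$ implies $\Psi\le\nu+O(\rho^{1/2})$. All implied constants are computable from the test and do not depend on the auxiliary alphabets.

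Let $P_x$ be the law given $X=x=(a,b,c)$. For random probability vectors, $\xi\approx\zeta$ means $\mathbb E_x\|\xi-\zeta\|=O(\rho)$. Conditional laws on null events are chosen arbitrarily.

*Step 1: Each auxiliary predicts its own resampling law.* This step and the next give a robust form of the double Markov property (Csiszár and Körner, 2011). Define
$$K_a(u)=P(V\in\cdot\,|\,U=u,A=a),\quad L_b(v)=P(W\in\cdot\,|\,V=v,B=b),\quad M_c(w)=P(U\in\cdot\,|\,W=w,C=c).$$
By Pinsker's inequality, the law of each of $U,V,W$ under $P_x$ is within $O(\rho)$ of its unconditional law, and
$$P_x(V\in\cdot\,|\,U,W)\approx K_a(U),\quad P_x(W\in\cdot\,|\,V,U)\approx L_b(V),\quad P_x(U\in\cdot\,|\,W,V)\approx M_c(W).\tag{B.1}$$
Averaging gives $P_x(V\in\cdot\,|\,U)\approx K_a(U)$, and similarly for the other two. Up to $O(\rho)$ in norm, it follows that:

1. under $P_x$, any two auxiliaries are independent given the third;
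2. the $P_x$-laws of $(U,V)$, $(V,W)$ and $(W,U)$ depend only on $a$, $b$ and $c$, respectively.

Let $\xi(V)=P_x(U\in\cdot\,|\,V)$ and $\zeta(W)=P_x(U\in\cdot\,|\,W)$. By item 1,
$$\xi(V)\approx P_x(U\in\cdot\,|\,V,W)\approx\zeta(W).$$
Replace $P_x$ by the law under which $V$ and $W$ are independent given $U$, at a cost of $O(\rho)$. Jensen's inequality given $(U,V)$ then yields $\xi(V)\approx r_x(U):=\mathbb E_x[\zeta(W)|U]$. Consequently also $\mathbb E_x[\xi(V)|U]\approx r_x(U)$.

We next remove the dependence of $r_x$ on $x$. Let $\Lambda_x$ be the law of $(U,U^*)$, where $U\sim P_x$ and $U^*\sim r_x(U)$. Then $\Lambda_x=\mathbb E_x[\zeta(W)\otimes\zeta(W)]$, and $\Lambda_x$ is within $O(\rho)$ of $\mathbb E_x[\xi(V)\otimes\xi(V)]$. By (A.2), the map $y\mapsto y\otimes y/\|y\|$ is 3-Lipschitz on nonnegative vectors. So item 2 gives $\|\Lambda_x-\Lambda_{x'}\|=O(\rho)$ whenever $x$ and $x'$ share $c$ or share $a$.

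Follow the chain $(a,b,c),(e,c,c),(e,e,e)$ and apply (A.2) once more. This gives $r_x(U)\approx r_1(U)$ under $P_x$, where $r_1=r_{(e,e,e)}$. The same argument applies to $V$ with the intermediate triple $(a,e,a)$, and to $W$ with $(c,e,c)$. We obtain kernels $r_1,r_2,r_3$ such that, for every $x$,
$$P_x(U\in\cdot\,|\,V,W)\approx r_1(U),\quad P_x(V\in\cdot\,|\,W,U)\approx r_2(V),\quad P_x(W\in\cdot\,|\,U,V)\approx r_3(W).\tag{B.2}$$

*Step 2: Rounding to deterministic maps.* On any finite set there is a random map $h$ from distributions to points with $h(\mu)\sim\mu$ and $\Pr[h(\mu)\ne h(\mu')]\le\|\mu-\mu'\|$. To construct it, draw independent uniform pairs $(u_t,z_t)$ with $z_t\in[0,1]$, and let $h(\mu)$ be the first $u_t$ with $z_t<\mu(u_t)$.

Take such maps $h_1,h_2,h_3$ for the three alphabets, independent of each other and of all other variables. Set
$$\bar U=h_1(r_1(U)),\qquad\bar V=h_2(r_2(V)),\qquad\bar W=h_3(r_3(W)),$$
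$$\alpha_a=h_2\circ K_a,\qquad\beta_b=h_3\circ L_b,\qquad\gamma_c=h_1\circ M_c.$$
Resampling one coordinate from its law given the other two preserves $P_x$. By (B.2), passing one coordinate through its kernel $r_i$ therefore moves $P_x$ by $O(\rho)$. Kernels contract the norm, so the same holds for any set of coordinates. Thus, on average over the $h_i$, replacing any of $U,V,W$ by their barred versions changes the joint law by $O(\rho)$.

By (B.1) and (B.2), $r_2(V)\approx K_a(U)$. Hence $r_2(V)\approx K_a(\bar U)$. Since $h_2$ is independent of $(X,\bar U,V)$, we get $\bar V=\alpha_a(\bar U)$ with $P_x$-probability $1-O(\rho)$. By symmetry, with probability $1-O(\rho)$,
$$\bar V=\alpha_A(\bar U),\qquad\bar W=\beta_B(\bar V),\qquad\bar U=\gamma_C(\bar W).\tag{B.3}$$

For each realization of the $h_i$, the loss $H(f_j(X)|\bar U,\bar V)-H(f_j(X)|U,V)$ is nonnegative. Conditioning reduces entropy, so the mean loss is at most the same difference computed under the averaged law. That difference is $O(\rho^{1/2})$ by Observations 2.1 and 2.2.

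By Markov's inequality, we can fix a realization for which (B.3) fails with probability $O(\rho)$ and every loss is $O(\rho^{1/2})$. Let $p_1,p_2,p_3$ be the resulting laws of $\bar U,\bar V,\bar W$. These variables are now functions of $U,V,W$ respectively, so their laws under each $P_x$ are within $O(\rho)$ of $p_1,p_2,p_3$.

The law of $(X,\bar U,\bar V)$ is therefore within $O(\rho)$ of that of the regular pair defined by $p_1$ and $(\alpha_a)$. Lemma B.1 and the two observations give
$$\Psi(U,V)=\mathrm{score}(p_1,\alpha)+O(\rho^{1/2}).\tag{B.4}$$

*Step 3: An approximate action.* Equip the three alphabets with $p_1,p_2,p_3$. Call a map between them *good* if it carries the measure of its domain to within $O(\rho)$ of the measure of its target. Write $f\simeq g$ if $f=g$ outside a set of measure $O(\rho)$. A composition of boundedly many good maps is good, and composition with good maps preserves $\simeq$.

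Every element of $\mathcal G$ occurs in each coordinate of some triple in $\mathcal X$. So (B.3) shows that all $\alpha_a,\beta_b,\gamma_c$ are good. For each $(a,b,c)\in\mathcal X$, it also shows that $\gamma_c\beta_b\alpha_a$ and its two cyclic shifts are $\simeq\mathrm{id}$. Thus two triples $(a,b,c)$ and $(a',b',c)$ satisfy
$$\beta_b\alpha_a\simeq\beta_{b'}\alpha_{a'}\gamma_c\beta_b\alpha_a\simeq\beta_{b'}\alpha_{a'}.$$
In particular, $\beta_e\alpha_b\simeq\beta_b\alpha_e$ and $\beta_b\alpha_a\simeq\beta_e\alpha_{ba}$.

Define $\theta_g=\gamma_e\beta_e\alpha_g$. Then $\theta_e\simeq\mathrm{id}$ and $\alpha_e\theta_g\simeq\alpha_g$. Whenever $a,b,ba\in\mathcal G$,
$$\theta_b\theta_a\simeq\gamma_e\beta_b\alpha_e\theta_a\simeq\gamma_e\beta_b\alpha_a\simeq\theta_{ba}.\tag{B.5}$$
Moreover, for all $u$ outside a set of measure $O(\rho)$ and all $g\in\mathcal G$,
$$\theta_g(u)=u\iff\alpha_g(u)=\alpha_e(u).\tag{B.6}$$
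For the forward implication apply $\alpha_e$, and for the converse apply $\gamma_e\beta_e$.

*Step 4: An exact action.* Choose integers $m_u\ge0$ such that $p'(u)=m_u/\sum_{u'}m_{u'}$ is within $\rho$ of $p_1$. Let
$$\Omega=\{(u,j):1\le j\le m_u\},\qquad\Theta_g(u,j)=(\theta_g(u),j).$$
For a free generator $t$, let $D_t=\{u:\theta_{t^{-1}}\theta_t(u)=u\}$. The map $\theta_t$ is injective on $D_t$. Hence $\Theta_t$ injects
$$\Omega_t=\{(u,j):u\in D_t,\ j\le\min(m_u,m_{\theta_t(u)})\}$$
into $\Omega$. The fraction of $\Omega$ outside $\Omega_t$ is
$$p'(D_t^c)+\sum_{u\in D_t}\big(p'(u)-p'(\theta_t(u))\big)^+\le p'(D_t^c)+\|(\theta_t)_*p'-p'\|=O(\rho).$$
Extend the injection to a permutation $\sigma(t)$ of $\Omega$. Its inverse agrees with $\Theta_{t^{-1}}$ on $\sigma(t)\Omega_t$. Since the group is free, these permutations define an action $\sigma$.

Permutations preserve the uniform law on $\Omega$. So induction on word length, using (B.5), shows that $\sigma(g)=\Theta_g$ outside a fraction $O(\rho)$ of $\Omega$ for every $g\in\mathcal G$. Now $\Theta_g$ fixes $(u,j)$ exactly when $\theta_g$ fixes $u$. By (B.6),
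$$\mathrm{score}(p_1,\alpha)\le\mathrm{val}(\sigma)+O(\rho)\le\nu+O(\rho).$$
Together with (B.4), this proves the lemma. ∎

**Proof of Theorem 3.2.** Given an action $\sigma$, let $U$ be uniform on $\Omega$ and independent of $X$. Put $V=\sigma(A)U$ and $W=\sigma(B)V=\sigma(C)U$. Then $\Pi=0$ and $\Psi(U,V)=\mathrm{val}(\sigma)$. Combining this with Lemma B.2 gives, for every $\kappa>0$,
$$\nu\le\sup_{U,V,W}\big(\Psi-\Pi/\kappa\big)\le\nu+\sup_{\pi\ge0}\big(C_0\pi^{1/4}-\pi/\kappa\big)\le\nu+C_0^{4/3}\kappa^{1/3}.$$

Given $\varepsilon$, choose rationals $c'_j$ with $\sum_{j\ge1}|c_j-c'_j|\ln n\le\varepsilon/3$. Choose a rational $\kappa>0$ with $\kappa\sum_j|c'_j|\le1$ and $C_0^{4/3}\kappa^{1/3}\le\varepsilon/3$.

Let $Y$ equal $(j,f_j(X))$ with probability $\kappa(c'_j)^+$ for each $j\ge1$, and an erasure symbol otherwise. Define $Z$ in the same way with probabilities $\kappa(c'_j)^-$. These channels are rational, and
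$$I(U,V;Y)-I(U,V;Z)=\kappa\sum_{j\ge1}c'_jI(f_j(X);U,V).$$
Therefore $|\Phi/\kappa+c_0-\nu|\le2\varepsilon/3$. An algorithm that approximates $\Phi$ would approximate $\nu$, and by Theorem B.1 would solve the halting problem.

Conversely, $\Phi$ is the supremum of the bounded, uniformly computable sequence $\mathrm{Val}_N$. A halting oracle therefore suffices to approximate it. ∎

## C Proofs of Section 4

**Proof of Proposition 4.1.** Apply Proposition 3.1 with $\delta=\varepsilon^2/n$. The chains $U'_i-U_i-X$ and $U_i-X_i-X$ give $U'_i-X_i-X$. By data processing and Observation 2.1,
$$0\le H(X|U'_S)-H(X|U_S)\le\varepsilon.$$
So $I(X;U_S|U_{S^c})=H(X|U_{S^c})-H(X|\mathbf U)$ rises by at most $\varepsilon$. The least expected distortion is a 1-Lipschitz function of the posterior, so it rises by at most $\delta$. ∎

**Proof of Proposition 4.2.** Taking $S=[k]$ in (4.1) gives $\mathrm{TC}(\mathbf U)\le k\ln n$. Each $\mathrm{TC}(U_S)$ is valid and balanced at every index. Apply Proposition 3.2 with $T=\emptyset$ and accuracy a small multiple of $\varepsilon$, so that every right side of (4.1) falls by at most $\varepsilon$.

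Let $S_0=\{i:R_i>\varepsilon\}$, and make $U'_i$ constant for $i\notin S_0$. For the new rates, the constraint for $S$ reduces to the constraint for $S\cap S_0$. If that set is nonempty, its left side has fallen by at least $\varepsilon$. ∎

**Proof of Proposition 4.3.** Proposition 3.1 preserves the first two coordinates to within $\varepsilon$, with a size $N_1$ polynomial in $1/\varepsilon$. If $z\ge\ln N_1$, this pair works. Otherwise apply Proposition 3.2 with $T=\emptyset$, $\tau=\ln N_1$ and accuracy a small multiple of $\varepsilon$. ∎

In each case, the admissible joint laws of a given size form a rational polytope. For Section 4.1 this is because the Markov constraints are linear once $p$ is fixed. A finite search over the polytope then approximates the region in Hausdorff distance. For Section 4.2 the search allows a small slack in (4.1), which the last step of that proof removes. For Section 4.3 we also use that the third coordinate can be raised freely, by adjoining a common independent variable to $U$ and $V$.

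## D Details of Example 1.1

Suppose $(U,V)$ has size $N$ and (1.1) is at most $\varepsilon\le1/32$. For $r\in\{0,1\}$, let
$$\Delta_r=H(U,X|R=r)-H(V|R=r)=H(U,X|V,R=r)-H(V|U,X,R=r).$$
The second form gives $|\Delta_0|+|\Delta_1|\le2\varepsilon$. The first gives
$$\begin{aligned}\Delta_1-\Delta_0=\ln2&+\Big[\tfrac12H(U|X=1)+\tfrac12H(U|X=2)-H(U|X=0)\Big]\\&-\big[H(V|R=1)-H(V|R=0)\big].\end{aligned}$$
By Pinsker's inequality, the conditional laws compared in each bracket are within total variation $t=2\sqrt{2\varepsilon}\le\frac12$. By Fano's inequality for a maximal coupling, each bracket is at most $t\ln N+h(t)$ in absolute value, where $h$ is the binary entropy. Thus
$$\ln2\le2\varepsilon+2t\ln N+2h(t).$$
This excludes $\varepsilon=0$ and gives $\ln N=\Omega(\varepsilon^{-1/2})$ as $\varepsilon\to0$.

If $I(U;X)=I(V;R)=0$, both brackets vanish. Since $|\Delta_0|+|\Delta_1|$ is always at most twice (1.1), the value of (1.1) is then at least $\frac12\ln2$, as stated in Remark 3.1.
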